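\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\def\R{\mathbb R}
\def\Y{\mathcal Y}
\def\W{\mathcal W}
\def\Z{\mathcal Z}
\def\T{\mathcal T}
\def\d{\mathrm d}
\def\e{\mathrm e}
\def\eps{\varepsilon}
\def\kk{\mathsf k}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Bound states and chemical reactions in the Boltzmann--Grad limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the Boltzmann equation of a chemically reacting gas from Newton's equations for its atoms. The molecules are the bound states of an arbitrary stable interaction of finite range, and their collisions may excite them, exchange atoms between them or dissociate them. The collision operator is given by the exact multichannel scattering map, on which nothing is assumed.

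The derivation holds for a short time for data of any size, and for all times for a rare cloud in vacuum.
\end{abstract}

\section{Introduction}

Lanford's theorem \cite{Lan75} and its extensions to potentials of finite range \cite{GST13,Kin75,PSS14} derive the Boltzmann equation from Newton's laws for a short time. For a rare cloud of hard spheres the derivation holds for all times \cite{IP89}, and it has recently been carried to the lifespan of a regular solution, for hard spheres \cite{DHM24} and for potentials \cite{DJW26,OAI26}. In all these results, the limiting gas consists of structureless particles, and two particles leave each collision. Attractive wells are allowed in \cite{OAI26,PSS14}, but bound states carry no mass in the limit. In a real gas, however, atoms are bound into molecules, and collisions change the molecules. Kinetic equations for such gases have long been in use \cite{Gio99,LH60,PX49,RS99}. They have been obtained from particle models in which the reactions are prescribed random jumps (see \cite{MP08}) but, as far as we know, never from a Hamiltonian dynamics. We give such a derivation here.

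Three difficulties stand in the way. First, dissociation conflicts with the uniform bounds on correlation functions on which Lanford's proof rests. In microscopic units, each molecule contributes a factor $\eps$ to the phase space density, $\eps$ being the range of the forces. When two molecules break into three, Liouville's theorem gives the fragments a joint density of order $\eps^2$, instead of the order $\eps^3$ of three independent molecules. Second, a collision of molecules is a many-body problem, and no regularity of its scattering map is available to exclude recollisions. Third, a molecule vibrates about $\eps^{-1}$ times between two collisions, and this motion need be neither integrable nor ergodic. For the first point, we use the expansion in dynamical clusters \cite{Sin74} developed for hard spheres in \cite{BGSS22}. We estimate it by moving whole clusters with Galilean transformations, which does not require knowing what happens inside them. For the two other points, we show that Liouville's theorem and the mean ergodic theorem are enough.

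Our results are as follows. In Section \ref{Sec_scat}, we define molecules as bound states of the atoms and show that almost every collision of two molecules ends in two or more molecules (Lemma \ref{Lem_prod}). This defines a collision operator $Q$, and we solve in Section \ref{Sec_eq} the equation
$$
\partial_tf+v\cdot\nabla_xf=Q(f,f)
$$
for the density $f(t,x,v,y)$ of molecules with position $x$, velocity $v$ and internal state $y$. The variable $y$ includes the chemical composition. The initial density is bounded by a Gaussian of amplitude $\varrho$, and the time interval $[0,T]$ is such that $\varrho\min(T,1)$ is small. In Section \ref{Sec_clus}, we distribute about $\eps^{-2}$ molecules according to this density, let their atoms follow Newton's equations, and expand the mean of an observable in powers of the density. In Section \ref{Sec_lim}, we identify the limit of each term. This gives the main result, Theorem \ref{Thm_main}: on $[0,T]$, the empirical distribution of the molecules converges to $f$ as $\eps\to0$.

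Finally, a few words on the scope of the theorem. The interaction may contain many-body terms, as is usual for models of chemical bonds. The initial density and the test functions need only be measurable, and molecules of any size may form in the course of time. On the other hand, our time intervals are those of \cite{Lan75} and \cite{IP89}. We obtain neither a rate of convergence nor the reactive analogue of the long-time theorem of \cite{DHM24}.

\section{Multichannel scattering theory}\label{Sec_scat}

In this section, we work in microscopic units. Throughout the paper, $C$ is a constant independent of $\eps$ which may change from line to line, and a map is called nonsingular if preimages of null sets are null.

\subsection{Atoms and molecules}

There are finitely many species of atoms, each with a positive mass. A finite set $I$ of atoms, with masses $m_i$, positions $q_i\in\R^3$ and velocities $v_i$, has total mass $M_I$ and energy $H_I:=\frac12\sum_im_i|v_i|^2+V_I(q)$.

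\begin{Assumption}[Interaction]\label{Ass_V}
The functions $V_I:(\R^3)^I\to\R\cup\{+\infty\}$ are continuous, of class $C^2$ where they are finite, and invariant under translations and under relabellings which preserve the species. They vanish for a single atom. Moreover,
\begin{enumerate}
\item[(i)] $V_{I\sqcup J}=V_I+V_J$ whenever $|q_i-q_j|\ge1$ for all $i\in I$ and $j\in J$,
\item[(ii)] there is $E_0\ge0$ such that $V_I\ge-E_0|I|$ for all $I$.
\end{enumerate}
\end{Assumption}

The Newtonian flow on $\{V_I<\infty\}$ is then complete, preserves Lebesgue measure and commutes with translations and Galilean boosts. The conserved quantity $h:=(E_0+1)|I|+H_I$ satisfies
\begin{equation}\label{Eq_h}
|I|\le h\qquad\hbox{and}\qquad\sum_i|v_i|\le Ch.
\end{equation}
Two sets of atoms are \emph{in contact} if their distance is at most $1$. Up to their first contact, their separate motions form the motion of their union, and $h$ is additive.

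The \emph{internal state} $y=(q_i,p_i)_{i\in I}$ consists of the species of the atoms and of their positions and velocities relative to the centre of mass. We write $\psi_t$ for its flow, and call $y$ a \emph{bound state} if $\{\psi_ty\}_{t\in\R}$ is bounded. A single atom is a bound state.

\begin{Example}[Many-body bonds]\label{Ex_bond}
Let $\sum_{i<j}\phi(q_i-q_j)$ satisfy Assumption \ref{Ass_V}. Let $\zeta\in C^2(\R^3)$ vanish outside the unit ball, and let $F\in C^2(\R)$ be bounded from below with $F(0)=0$. Then
$$
V_I=\sum_{i<j}\phi(q_i-q_j)+\sum_iF\Big(\sum_{j\ne i}\zeta(q_i-q_j)\Big)
$$
satisfies Assumption \ref{Ass_V}. The function $F$ can favour a given number of neighbours.
\end{Example}

\begin{Example}[Dissociation]\label{Ex_dis}
Take three species $\mathsf A,\mathsf B,\mathsf C$ of unit mass, with radial pair potentials of range $1$. Let $\phi_{\mathsf{AB}}$ be smooth with a negative minimum away from the origin, $\phi_{\mathsf{AC}}=0$ and $\phi_{\mathsf{BC}}(q)=(|q|^{-1}-1)_+^3$. If the potentials between like atoms are smooth, nonnegative and large enough for $|q|\le1/2$, a count of the atoms in small cubes gives (ii). Each state of a pair $\mathsf{AB}$ with negative internal energy is bound.
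\end{Example}

\subsection{Asymptotic completeness}

For pair potentials, the break-up of almost every orbit into bound states is due to Hunziker \cite{Hun68}. We include a proof covering Assumption \ref{Ass_V}. It uses a one-dimensional variant of the convex functions of Graf and Derezi\'nski \cite{Der92,Gra90}. Let $\kappa$ be the inverse of the smallest atomic mass.

\begin{Lemma}[Convexity]\label{Lem_conv}
For each motion of $I$, unit vector $e$ and $\lambda\in\R$, the function
$$
G(t):=\max_{J\subset I}\Big\{\sum_{i\in J}m_i\big(e\cdot q_i(t)-\lambda t\big)-\kappa M_J(M_I-M_J)\Big\}
$$
is convex. If $J$ realises the maximum at $t_0$, its term is affine near $t_0$.
\end{Lemma}

\begin{proof}
Set $u_i:=e\cdot q_i(t_0)-\lambda t_0$. Comparing $J$ with $J\setminus\{i\}$ and $J\cup\{j\}$, we get
$$
u_i\ge\kappa(M_I-2M_J+m_i)\quad(i\in J),\qquad u_j\le\kappa(M_I-2M_J-m_j)\quad(j\notin J).
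$$
So $u_i-u_j\ge2$, and the momentum of $J$ is constant near $t_0$. Thus the continuous function $G$ has a local supporting line at each point, which implies convexity.
\end{proof}

Let $\Y$ be the set of internal states, of all compositions, such that $|q_i(t)|\le2\kappa M_I$ for all $i$ and all $t\in\R$. We identify states which differ by a relabelling, although we keep the labels when following given atoms. The set $\Y$ carries the invariant measure induced by Lebesgue measure, each species of single atom having mass one.

\begin{Proposition}[Asymptotic completeness]\label{Prop_AC}
Almost every bound state belongs to $\Y$. For almost every state of $I$, there is a partition of $I$ into fragments which, after some time, are never in contact, have distinct centre-of-mass velocities and have internal states in $\Y$.
\end{Proposition}

\begin{proof}
Let $e$ range over the coordinate vectors and their opposites. For a bound state and $\lambda=0$, the function $G$ is bounded on $\R$, hence constant. So a maximiser $J$ at $t=0$ satisfies $e\cdot\sum_{i\in J}m_ip_i=0$. Outside a null set this forces $J=\varnothing$ or $J=I$, and thus $G\equiv0$. Taking $J=\{i\}$ gives $e\cdot q_i(t)\le\kappa M_I$, which proves the first claim.

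For an arbitrary motion, the velocities are bounded, and
$$
\lim_{t\to\infty}G(t)/t=\lim_{t\to\infty}\sum_im_i\big(e\cdot q_i(t)/t-\lambda\big)_+
$$
exists for each $\lambda$. So the measures $\sum_im_i\delta_{e\cdot q_i(t)/t}$ converge to a measure of finite support. The limit set of $e\cdot q_i(t)/t$ is connected and contained in this support. Therefore $q_i(t)/t$ converges. Define the fragments by grouping the atoms with the same limit. They are eventually out of contact. In the centre-of-mass frame of one fragment, its own function $G$, with $\lambda=0$, is convex and $o(t)$, hence nonincreasing. So its internal motion is bounded in the future.

We conclude with Schwarzschild's argument. The set $F_r$ of internal states with $|q(t)|\le r$ for all $t\ge0$ and $h\le r$ has finite measure, and $\psi_tF_r\subset F_r$ for $t\ge0$. So almost every point of $F_r$ lies in $\bigcap_{j\in\mathbb N}\psi_jF_r$ and is a bound state. Since the flow of $I$ at integer times preserves null sets, the claim follows.
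\end{proof}

A \emph{molecule} is a point $w=(v,y)\in\W:=\R^3\times\Y$, where $v$ is the velocity of the centre of mass. We set $\psi_tw:=(v,\psi_ty)$. The invariant sets $\{h\le R\}\subset\W$ have finite measure. So, by the mean ergodic theorem, the time averages along $\psi_t$ converge strongly in $L^1(\W)$ to a positive projection $P$ onto the invariant functions. It follows, first for step functions and then by density, that
\begin{equation}\label{Eq_erg}
\lim_{\eps\to0}\int\d s\,g(s)\circ\psi_{(s-t)/\eps}=\int\d s\,Pg(s)\quad\hbox{in }L^1
\end{equation}
for all $t\in\R$ and $g\in L^1(\R;L^1)$. The same holds for any measure-preserving flow on a space exhausted by invariant sets of finite measure.

\subsection{Collisions and their products}

Consider the separate motions of two sets of atoms, the second one being translated by $\xi\in\R^3$. A \emph{touching} is a quadruple $(s,i,j,\omega)$, with $\omega\in\mathbb S^2$, such that $q_j(s)+\xi=q_i(s)+\omega$. The area formula gives the flux formula
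\begin{equation}\label{Eq_flux}
\int\d\xi\sum_{\rm touchings}F=\sum_{i,j}\int\d s\,\d\omega\,\big|\omega\cdot\big(\dot q_i(s)-\dot q_j(s)\big)\big|\,F.
\end{equation}
Two touchings almost never occur at the same time. Indeed, this requires either that $\omega$ lie on a second unit sphere, or that $q_i-q_j=q_{i'}-q_{j'}$ at time $s$, which is a null condition on the initial states.

A parameter $c=(w,w_*,i,j,\omega)$, where $i$ and $j$ are atoms of $w$ and $w_*$, describes the molecule $w$ centred at $0$ and the molecule $w_*$ centred at $r_*:=q_i-q_{*j}+\omega$. We call $c$ a \emph{collision} if the separate motions of these molecules are not in contact at any negative time. On the set $\Gamma$ of collisions we put the measure
$$
\d c:=\big|\omega\cdot(v+p_i-v_*-p_{*j})\big|\,\d w\,\d w_*\,\d\omega,
$$
summed over $i$ and $j$. By \eqref{Eq_h},
\begin{equation}\label{Eq_rate}
\sum_{i,j}\int\d\omega\,\big|\omega\cdot(v+p_i-v_*-p_{*j})\big|\le C\,h(w)h(w_*).
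\end{equation}

\begin{Lemma}[Products]\label{Lem_prod}
For almost every $c\in\Gamma$, the motion issued from $c$ coincides, for large times, with the free motion of $\ell\ge2$ molecules with distinct velocities. Let $r_k$ and $w_k$ be the centres and states of these \emph{products}, extrapolated freely to time $0$. Then $\sum_kh(w_k)=h(w)+h(w_*)$, and the map
$$
\Gamma\times[0,1]\ni(c,\sigma)\mapsto(\psi_\sigma w_1,\ldots,\psi_\sigma w_\ell)
$$
is nonsingular.
\end{Lemma}

\begin{proof}
Consider the state reached at time $\sigma$ from the collision $c$ translated by $x$. For $\sigma<0$, the two molecules move freely, and \eqref{Eq_flux} shows that this state is a nonsingular function of $(x,c,\sigma)$. Composing with the flow at time $2$, we get the same property for $\sigma\in[0,1]$. The exceptional set of Proposition \ref{Prop_AC} is invariant under the flow and under translations, so almost every $c$ avoids it. One has $\ell\ge2$ since the motion is unbounded in the past when $v\ne v_*$.

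On each of countably many measurable pieces, the map from a state to its extrapolated fragments is the full flow for an integer time followed by the backward flows of the fragments. So it is nonsingular, and it remains so when the centres are forgotten.
\end{proof}

\section{The reactive Boltzmann equation}\label{Sec_eq}

For $f,g\in L^1(\W,h\,\d w)$, Lemma \ref{Lem_prod} and \eqref{Eq_rate} allow us to define a density $\widetilde Q(f,g)$ by
\begin{equation}\label{Eq_Q}
\int\widetilde Q(f,g)\,\varphi
:=\frac12\int_\Gamma\d c\,f(w)g(w_*)\Big\{\sum_k\int_0^1\d\sigma\,\varphi(\psi_\sigma w_k)-\varphi(w)-\varphi(w_*)\Big\}
\end{equation}
for all bounded $\varphi$, provided that $h^2f$ and $h^2g$ are also integrable. The \emph{collision operator} is $Q:=P\widetilde Q$. Thus $Q(f,g)$ is the invariant density whose integral against an invariant function $\varphi$ is \eqref{Eq_Q}, in which the average over $\sigma$ then disappears.

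Set $\Z:=\R^3\times\W$ and $(\T_tf)(x,v,y):=f(x-tv,v,y)$. The reactive Boltzmann equation $\partial_tf+v\cdot\nabla_xf=Q(f,f)$ is understood as
\begin{equation}\label{Eq_Boltz}
f(t)=\T_tf_0+\int_0^t\d s\,\T_{t-s}Q\big(f(s),f(s)\big).
\end{equation}

\begin{Assumption}[Initial density]\label{Ass_f}
The function $f_0:\Z\to[0,\infty)$ is measurable, invariant under $\psi_t$, and carried by molecules with at most $N_0$ atoms. There are $\varrho,\beta>0$ such that $f_0\le\varrho\,\e^{-\beta(h+|x|^2)}$.
\end{Assumption}

The invariance holds, for instance, if $f_0$ depends on $y$ only through the composition and the internal energy. From now on, $T\in(0,\infty]$ satisfies
\begin{equation}\label{Eq_small}
\varrho\,\theta(T)\le c_0,\qquad\hbox{where}\quad\theta(t):=\int_0^t\frac{\d s}{(1+s)^3}\le\min(t,1/2).
\end{equation}
The constant $c_0>0$ depends only on the interaction, $N_0$ and $\beta$, and will be decreased finitely many times. The next lemma is the classical tree solution of the multiplicative coagulation equation, used as a majorant.

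\begin{Lemma}[Majorant]\label{Lem_maj}
Let $M_{n,p}\ge0$, for $n,p\ge1$, satisfy $M_{1,p}(t)\le\varrho_1\,p!\,\gamma^{-p}$ and, for $n\ge2$,
\begin{equation}\label{Eq_rec}
M_{n,p}(t)\le L\int_0^t\frac{\d s}{(1+s)^3}\sum_{l=1}^{n-1}\sum_{q=0}^p\binom pqM_{l,q+1}(s)M_{n-l,p-q+1}(s).
\end{equation}
Then $M_{n,p}(t)\le27\varrho_1\big(54L\gamma^{-2}\varrho_1\theta(t)\big)^{n-1}(3/\gamma)^p\,p!$.
\end{Lemma}

\begin{proof}
By Cayley's formula, $\Pi_n:=(\sum_ik_i)^{n-2}\prod_ik_i$ is the sum, over the trees on $\{1,\ldots,n\}$, of the products of $k_ik_j$ over the edges. Set
$$
\mu_{n,p}:=\frac1{n!}\int_{\R_+^n}\Big(\sum_ik_i\Big)^p\Pi_n\prod_i\varrho_1\gamma\e^{-\gamma k_i}\d k_i
=\frac{\varrho_1^n\,(3n+p-3)!}{\gamma^{2n+p-2}\,n!\,(2n-1)!}\,.
$$
Cutting an oriented edge of a tree shows that the double sum in \eqref{Eq_rec}, with $\mu$ in place of $M$, equals $2(n-1)\mu_{n,p}$. By induction, $M_{n,p}(t)\le(2L\theta(t))^{n-1}\mu_{n,p}$. It remains to use $(3n+p-3)!\le3^{3n+p}\,n!\,(2n-1)!\,p!$.
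\end{proof}

For a function $f$ on $\Z$, set
$$
f^\sharp_t(u,y):=\mathop{\rm ess\,sup}_x\Big|f\Big(x,u+\frac x{1+t},y\Big)\Big|,\qquad
\|f\|_{t,p}:=(1+t)^3\int_\W h^pf_t^\sharp.
$$
We call a solution \emph{admissible} if, on each bounded time interval, $\int\e^{\gamma'h}f(t)^\sharp_t$ is bounded for some $\gamma'>0$.

\begin{Theorem}[Existence and uniqueness]\label{Thm_eq}
Under Assumptions \ref{Ass_V} and \ref{Ass_f} and Condition \eqref{Eq_small}, Equation \eqref{Eq_Boltz} has a unique admissible solution up to time $T$. It is given by $f=\sum_{n\ge1}f_n$, where $f_1(t):=\T_tf_0$ and
\begin{equation}\label{Eq_Wild}
f_n(t):=\sum_{l=1}^{n-1}\int_0^t\d s\,\T_{t-s}Q\big(f_l(s),f_{n-l}(s)\big),\qquad n\ge2.
\end{equation}
\end{Theorem}

\begin{proof}
One has $(\T_{t-s}f)^\sharp_t(u,y)=f^\sharp_s\big(\frac{1+t}{1+s}u,y\big)$, and $h(u,y)$ increases with $|u|$. So $\|\T_{t-s}f\|_{t,p}\le\|f\|_{s,p}$ for $s\le t$. Let $Q_+$ be defined as $Q$, with the minus signs replaced by plus signs. It is positive and commutes with translations of the velocity. Hence $Q(f,g)^\sharp_t\le Q_+(f^\sharp_t,g^\sharp_t)$. Since $\sum_kh(w_k)^p\le(h(w)+h(w_*))^p$ for $p\ge1$, the bound \eqref{Eq_rate} gives
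\begin{equation}\label{Eq_bil}
\|Q(f,g)\|_{t,p}\le\frac C{(1+t)^3}\sum_{q=0}^p\binom pq\|f\|_{t,q+1}\|g\|_{t,p-q+1}.
\end{equation}
Moreover $(f_0)^\sharp_0\le\varrho\,\e^{-2\gamma h}$ for some $\gamma>0$, so $\|f_0\|_{0,p}\le C\varrho\,p!\,\gamma^{-p}$. Lemma \ref{Lem_maj} applies to $\|f_n(t)\|_{t,p}$, and the series converges to an admissible solution if $c_0$ is small.

Let $g$ be the difference of two admissible solutions which agree up to time $t_0$, and set $G_r(t):=(1+t)^3\int h\,\e^{rh}g(t)^\sharp_t$. The same estimates, with the superadditive weight $h\,\e^{rh}$, give
$$
G_r(t)\le\frac C{r'-r}\int_{t_0}^t\d s\,G_{r'}(s),\qquad0<r<r'\le\gamma'/2.
$$
After $j$ iterations, $G_{\gamma'/4}(t)\le C\big(Cj(t-t_0)\big)^j/j!$. This tends to zero when $t-t_0$ is less than a fixed constant, and uniqueness follows step by step.
\end{proof}

\begin{Remark}
The bracket in \eqref{Eq_Q} vanishes when $\varphi$ is the momentum, the energy or the number of atoms of one species. For $\varphi=1$ it equals $\ell-2\ge0$, so the number of molecules is not conserved. When $\varphi$ is the characteristic function of a composition, \eqref{Eq_Q} is the kinetic form of the law of mass action, with rates given by the scattering of the atoms.
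\end{Remark}

\begin{Example}[Dissociation, continued]
Let a pair $\mathsf{AB}$ be at rest at its equilibrium distance, and let $\mathsf C$ arrive along its axis, on the side of $\mathsf B$, with a large speed $u$. The encounter of $\mathsf B$ and $\mathsf C$ lasts a time $O(1/u)$, and the force between $\mathsf A$ and $\mathsf B$ is bounded. So $\mathsf B$ acquires the speed $u+O(1/u)$, crosses the range of $\mathsf A$ and escapes. It leaves behind the slow atoms $\mathsf A$ and $\mathsf C$, which do not interact. This persists for nearby data. Thus the reaction $\mathsf{AB}+\mathsf C\to\mathsf A+\mathsf B+\mathsf C$ has positive measure in $\Gamma$.
\end{Example}

\section{Dynamical clusters}\label{Sec_clus}

We now pass to macroscopic units, in which the atoms obey
\begin{equation}\label{Eq_Newton}
m_i\ddot x_i=-\nabla_{x_i}\big(V_I(x/\eps)\big)
\end{equation}
and contact means distance at most $\eps$. The point $z=(x,v,y)\in\Z$ stands for atoms with positions $x+\eps q_i$ and velocities $v+p_i$. Its free motion is $\Phi^\eps_tz:=(x+tv,v,\psi_{t/\eps}y)$. A family $(z_\alpha)_{\alpha\in S}$ is \emph{separated} if no two of its members are in contact at time $0$. We often denote a family by its index set $S$. The motion of a separated subset of $S$ always means the solution of \eqref{Eq_Newton} for the atoms of this subset alone.

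The initial state of the gas is drawn from the grand canonical probability measure proportional to
\begin{equation}\label{Eq_GC}
\frac{\eps^{-2n}}{n!}\,\mathbf 1_{\rm sep}\prod_{\alpha=1}^nf_0(z_\alpha)\,\d z_\alpha,\qquad n\ge0.
\end{equation}
To read off the molecules at time $t$, we join two atoms when their distance is at most $\eps^{3/4}$. This length lies between the size of a molecule and the typical spacing $\eps^{2/3}$. A connected component whose internal state belongs to $\Y$ is an \emph{observed molecule}, and defines a point $z\in\Z$. The empirical measure is
$$
\pi^\eps_t(\varphi):=\eps^2\sum_{z\text{ observed at time }t}\varphi(z).
$$

A separated family $S$ is a \emph{cluster} at time $t$ if it cannot be split into two nonempty subsets whose motions have no contact during $[0,t]$. We write $\chi_t(S)$ for the characteristic function of this property, and $\tau(S)$ for the first time at which it holds. Each separated family is uniquely partitioned into clusters with no mutual contact during $[0,t]$.

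A cluster $S$ with $|S|\ge2$ splits into two subsets $A$ and $B$, both clusters at time $\tau(S)$, whose first contact occurs at $\tau(S)$. Indeed, the clusters present just before $\tau(S)$ are connected by their contacts at $\tau(S)$, and one can take for $B$ a leaf of a spanning tree.

Fix a finite $t\le T$ and a Borel function $\varphi$ with $|\varphi|\le1$. For a cluster $S$, let $\Xi_t(S)$ be the sum of $\varphi$ over the molecules observed at time $t$ in the motion of $S$. For a separated family, let $\Xi_t$ be the sum of these quantities over its clusters at time $t$. Set
$$
Z(\zeta,\lambda):=\sum_{n\ge0}\frac{\zeta^n\eps^{-2n}}{n!}\int\mathbf 1_{\rm sep}\,\e^{\lambda\Xi_t}f_0^{\otimes n}.
$$

\begin{Proposition}[Cluster expansion]\label{Prop_exp}
There is $\lambda_0>0$ such that, for small $\eps$, the function $\eps^2\log Z$ is holomorphic on $\{|\zeta|<2,\ |\lambda|<\lambda_0\}$ and bounded uniformly in $\eps$, $t$ and $\varphi$. Moreover,
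\begin{equation}\label{Eq_obs}
\mathbb E\,\big|\pi^\eps_t(\varphi)-\eps^2\Xi_t\big|=O(\eps^{1/4}).
\end{equation}
\end{Proposition}

\begin{proof}
(i) For $u\in\R^3$, let $g_u$ add $u$ to all initial positions and velocities. It translates the motion at time $s$ by $(1+s)u$, and so preserves $\chi_s$ and $\tau$. Set $\kk(S):=\sum_\alpha\big(h(z_\alpha)+|x_\alpha|\big)$ and $\underline\kk(S):=\inf_u\kk(g_uS)$. Since the initial molecules have bounded size, \eqref{Eq_h} gives for the atoms of $S$
$$
\sum_i\Big|\frac\d{\d s}\frac{x_i(s)}{1+s}\Big|\le\frac{C\,\underline\kk(S)}{1+s}\,.
$$
The infimum is allowed because the left-hand side is invariant under $g_u$. A touching of $A$ and $g_uB$ means that $u=\big(x_i(s)-x_j(s)+\eps\omega\big)/(1+s)$. By the area formula, the set of $u$ for which the first contact occurs in an interval $J\subset(0,\infty)$ has measure at most
\begin{equation}\label{Eq_sweep}
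C\eps^2\,\underline\kk(A)\,\underline\kk(B)\int_J\frac{\d s}{(1+s)^3}\,.
\end{equation}
The set of $u$ giving a contact at time $0$ has measure at most $C\eps^3\underline\kk(A)\underline\kk(B)$.

(ii) For a function $F$ on $\Z^n$, let $[F]$ be the integral of $\sup_u|F\circ g_u|$ over the slice $x_1=0$. Let $F_0:=\varrho\,\e^{-\beta(h+|x|^2/2)}$, restricted to molecules with at most $N_0$ atoms, and set
$$
M_{n,p}(s):=\frac{\eps^{-2(n-1)}}{n!}\big[\chi_s\,\kk^pF_0^{\otimes n}\big].
$$
Then $M_{1,p}\le C\varrho\,p!\,\gamma^{-p}$ with $\gamma=\beta/2$. For $n\ge2$, split the cluster into $A$ and $B$ as above, expand $(\kk(A)+\kk(B))^p$, and take the suprema over $u$ separately for $A$ and $B$. Their relative parameter is integrated with \eqref{Eq_sweep}, over the times at which both are clusters. Since $\underline\kk\sup_u(\kk^qF)\le\sup_u(\kk^{q+1}F)$, we obtain \eqref{Eq_rec}.

Let $\nu$ be the measure on clusters with density $\zeta^n\eps^{-2n}\chi_t\,\e^{\lambda\Xi_t}f_0^{\otimes n}/n!$ on $\Z^n$. We have $|\Xi_t|\le\kk$ and $f_0^{\otimes n}\le\e^{-\beta|x_1|^2/2}F_0^{\otimes n}$. So Lemma \ref{Lem_maj} gives, for $|\zeta|\le2$, $|\lambda|\le\gamma/12$ and $c_0$ small,
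\begin{equation}\label{Eq_nu}
[\kk^d\nu]+\int\kk^d\,\d|\nu|\le C^{d+1}d!\,\varrho\,\eps^{-2},\qquad d\ge0,
\end{equation}
the bracket being summed over $n$.

(iii) Write $S\sim S'$ if two clusters are in contact during $[0,t]$. The partition into clusters gives
$$
Z=\sum_{m\ge0}\frac1{m!}\int\prod_{i<j}\mathbf 1_{S_i\not\sim S_j}\,\d\nu^{\otimes m}.
$$
We use Mayer's expansion with Penrose's tree inequality \cite{Pen67,PU09}. They state that $\log Z=\sum_{m\ge1}\frac1{m!}\int\phi_m\,\d\nu^{\otimes m}$, where $\phi_m$ depends only on the graph of the relation $\sim$ and $|\phi_m|$ is at most the number of its spanning trees, provided that the resulting series of bounds converges. For a tree with degrees $d_1,\ldots,d_m$, we integrate the leaves one after the other with (i) and \eqref{Eq_nu}. The result is at most
$$
\big(C\eps^2(\theta(T)+\eps)\big)^{m-1}\prod_{i=1}^mC^{d_i+1}d_i!\,\varrho\,\eps^{-2}.
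$$
For $m\ge2$, there are $(m-2)!/\prod_i(d_i-1)!$ trees with these degrees, and at most $4^m$ sequences of degrees. So the $m$-th term is at most $C\varrho\,\eps^{-2}\big(C\varrho(\theta(T)+\eps)\big)^{m-1}$, which proves the first claim.

(iv) The difference $|\eps^{-2}\pi^\eps_t(\varphi)-\Xi_t|$ is at most twice the number of atoms in those clusters which are within $\eps^{3/4}$ of another cluster at time $t$. Dropping exclusion constraints shows that the intensity of pairs of clusters is at most $\nu\otimes\nu$, with $\zeta=1$ and $\lambda=0$. Integrating over $u$ for one of the two clusters and using \eqref{Eq_nu}, we bound the mean number of these atoms by $C\varrho^2\eps^{9/4-4}$. This gives \eqref{Eq_obs}.
\end{proof}

By Cauchy's estimates, Proposition \ref{Prop_exp} implies
\begin{equation}\label{Eq_series}
\mathop{\rm Var}(\eps^2\Xi_t)=O(\eps^2),\qquad\eps^2\,\mathbb E\,\Xi_t=\sum_{n\ge1}a_n^\eps,\qquad|a_n^\eps|\le C2^{-n},
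\end{equation}
where $a^\eps_n$ is the coefficient of $\zeta^n$ in $\eps^2\partial_\lambda Z/Z$ at $\lambda=0$. Explicitly,
\begin{equation}\label{Eq_an}
a_n^\eps=\frac{\eps^{-2(n-1)}}{n!}\int\Theta\,f_0^{\otimes n},\qquad
(\mathbf 1_{\rm sep}\Xi_t)(S)=\sum_{S'\subset S}\Theta(S')\,\mathbf 1_{\rm sep}(S\setminus S'),
\end{equation}
the second relation being the recursive definition of $\Theta$. For a function $G$ of subsets, we write
$$
D_UG:=\sum_{E\subset U}(-1)^{|U\setminus E|}G(E).
$$
If $S$ is separated, then $\Theta(S)=D_S\Xi_t$.

\section{The Boltzmann--Grad limit}\label{Sec_lim}

It remains to find the limit of each $a^\eps_n$. In this section $T$ is finite, the number of initial molecules is bounded, and constants may depend on both. Until further notice, each initial molecule has at most $N_0$ atoms and satisfies $h\le R$. All velocities in the motions of separated families are then bounded. We set $\delta:=\eps^{1/2}$.

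\subsection{Linked families}

The \emph{normalised measure} $|\mathcal A|_\eps$ of a translation-invariant set $\mathcal A\subset\Z^S$ is $\eps^{-2(|S|-1)}$ times the measure of its slice $x_1=0$. We call $\mathcal A$ \emph{negligible} if $|\mathcal A|_\eps\to0$.

Two disjoint families \emph{meet} by time $t$ if a separated subset of one and a separated subset of the other are in contact during $[0,t]$. A family is \emph{linked} at time $t$ if, however it is split into two nonempty parts, these parts meet by time $t$. Clusters are linked. So is the union of two linked families which intersect or meet.

If two parts do not meet by time $t$, then $\mathbf 1_{\rm sep}$ factorises and $\Xi_t$ is additive on the unions of their subsets. Hence $\Theta(S)=0$ unless $S$ is linked at time $t$.

\begin{Lemma}[Counting]\label{Lem_count}
\begin{enumerate}
\item[(a)] If $S$ is linked at time $t$, each partition of $S$ into two or more blocks has two blocks which meet by time $t$.
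\item[(b)] If $\varnothing\ne S_0\subset S$ and $\mathcal A\subset\Z^{S_0}$ is translation invariant, then
$$
\big|\{S\hbox{ is linked at time }T,\ z_{S_0}\in\mathcal A\}\big|_\eps\le C|\mathcal A|_\eps,
$$
with $C$ of polynomial growth in $R$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If no two blocks meet, the motion of a separated subset is the union of the motions of its traces on the blocks. So one block does not meet the union of the others, which proves (a). For (b), start from the partition into $S_0$ and singletons, and merge two blocks which meet until one block is left. There are finitely many ways to do so. At each merger, the relative translation of the two blocks is confined to a set of measure $C\eps^2$, since the velocities are bounded.
\end{proof}

In particular, linked families have bounded normalised measure, and those which are not separated are negligible. Part (b) also allows us to discard the linked families which have a subfamily in a negligible set.

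For disjoint $A$ and $B$, and subsets $A'\subset A$ and $B'\subset B$, we define the \emph{touching measure} $\mathfrak m_\eps$. It is the product of the normalised measures on linked $A$ and linked $B$, with $A'$ and $B'$ separated, of $\d s\,\d\omega$ on $[0,T]\times\mathbb S^2$, and of the counting measure on the atoms $i$ of $A'$ and $j$ of $B'$. Its mass is bounded. Each of its points determines $A\cup B$ up to translation, through the condition $x_j(s)=x_i(s)+\eps\omega$ on the motions of $A'$ and $B'$. By \eqref{Eq_flux}, the image of $|\omega\cdot(\dot x_i-\dot x_j)|\,\mathfrak m_\eps$ is the normalised measure weighted by the number of touchings. So a set of vanishing touching measure gives a negligible set of families.

\begin{Lemma}[No second meeting]\label{Lem_second}
Outside a set of touching measure $O(\eps^{1/2})$, no separated subset of $A$ is in contact with a separated subset of $B$ at a time $s'\in[0,T]$ with $|s'-s|\ge\delta$.
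\end{Lemma}

\begin{proof}
Write $B$ as the boost by $u$ of a family with $v_1=0$. The latter families have bounded normalised measure, by Fubini's theorem and Lemma \ref{Lem_count} with a larger $R$. Fix all variables except $u$. The atoms of the subsets of $B$ are then at positions $X(s')+(s'-s)u$, with $X$ independent of $u$. A contact as in the statement gives a distance at most $C\eps$ at a time $s''\in\eps\mathbb Z$ with $|s''-s|\ge\delta/2$. For each $s''$, this confines $u$ to boundedly many balls of radius $C\eps/\delta$. The total measure is $C\eps^{-1}(\eps/\delta)^3=C\eps^{1/2}$.
\end{proof}

\subsection{Absence of recollisions}

We define recursively the \emph{regular} clusters $S$, together with a list $\Lambda(S)$ of free trajectories $t\mapsto\Phi_t^\eps z$, $t\in\R$. A single molecule is regular, and its list is its own trajectory. A larger cluster, with $\tau:=\tau(S)\le T$, is regular if the following conditions hold.
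\begin{enumerate}
\item[(R1)] Just before $\tau$, it consists of exactly two clusters $A$ and $B$. They are regular, and $\tau(A),\tau(B)\le\tau-2\delta$.
\item[(R2)] Their contact at time $\tau$ is a single touching, between some $a\in\Lambda(A)$ and $b\in\Lambda(B)$. It is a collision to which Lemma \ref{Lem_prod} applies. The list $\Lambda(S)$ is $\Lambda(A)\cup\Lambda(B)$, with $a$ and $b$ replaced by the products.
\item[(R3)] On $[\tau+\delta,T]$, the motion of $S$ is that of the members of $\Lambda(S)$, and their mutual distances exceed $\eps^{3/4}$.
\end{enumerate}
For small $\eps$, the members of $\Lambda(S)$ are thus the observed molecules on $[\tau+\delta,T]$.

\begin{Proposition}[Regular clusters]\label{Prop_reg}
\begin{enumerate}
\item[(a)] The clusters formed by time $T$ which are not regular are negligible.
\item[(b)] Consider $\mathfrak m_\eps$ with $A'=A$ and $B'=B$, restricted to clusters with $\tau(A),\tau(B)\le s$. Outside a set of vanishing measure, $A$ and $B$ are regular and formed before $s-2\delta$, so that the touching involves two members $a$ and $b$ of their lists and defines a parameter $c$. Moreover, $s$ is the time of first contact of $A$ and $B$ if and only if $c\in\Gamma$, and in this case $A\cup B$ is regular.
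\end{enumerate}
\end{Proposition}

\begin{proof}
We use two notions for variables defined on $\eps$-dependent spaces of bounded measure. A variable $\rho\ge0$ \emph{stays away from zero} if $\lim_{\eta\to0}\limsup_{\eps\to0}{\rm meas}\{\rho\le\eta\}=0$. A variable with values in a fixed finite measure space is \emph{diffuse} if, for each $\eta>0$ and all small $\eps$, its law has a density bounded uniformly in $\eps$ after removal of a set of measure $\eta$. Diffuseness is preserved by measure-preserving maps, even if they depend on $\eps$. It is also preserved by a fixed nonsingular map: one removes the preimage of the set where the image of the reference measure has a large density.

Write $x_\alpha(t)$ and $w_\alpha(t)=(v_\alpha,y_\alpha(t))$ for the centre and the state of $\alpha\in\Lambda(S)$. By induction on the number of initial molecules, we prove the proposition together with the following two properties of regular clusters under the normalised measure:
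\begin{enumerate}
\item[(H1)] the variable $(w_\alpha(0))_{\alpha\in\Lambda(S)}$ is diffuse,
\item[(H2)] the infimum of $|x_\alpha(t)-x_{\alpha'}(t)|/(t-\tau(S))$, over $\alpha\ne\alpha'$ and $t\in[\tau(S)+\delta,T]$, stays away from zero.
\end{enumerate}
For one molecule there is nothing to prove. Each larger cluster comes from a first contact as in (b), and its normalised measure is dominated by a multiple of the images of the measures $\mathfrak m_\eps$. So it is enough to work with $\mathfrak m_\eps$.

(i) \emph{Preliminaries.} We discard the points where $A$ or $B$ is not regular or is formed after $s-2\delta$, and the exceptional set of Lemma \ref{Lem_second}. Distinguishing finitely many cases, we fix $i$, $j$ and the atoms which compose each member of the two lists. We call the members other than $a$ and $b$ \emph{spectators}. By (H1) and the invariance of $\d w$, the variable
\begin{equation}\label{Eq_diff}
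\big(s,\omega,(w_\alpha(s))_{\alpha\in\Lambda(A)\cup\Lambda(B)}\big)
\end{equation}
is diffuse. So we may discard the points where $c$ is exceptional for Lemma \ref{Lem_prod}. Let $L(c)\ge1$ be a measurable bound for $|v_a-v_b|^{-1}$ and, if $c\in\Gamma$, for the break-up time, the $|r_k|$ and the inverse relative speeds of the products. Since $L$ is finite almost everywhere, $1/L(c)$ stays away from zero.

(ii) \emph{The new trajectories avoid each other.} Up to errors $O(\eps L(c))$, the positions relative to the point of collision are
$$
Y_\alpha(t):=x_\alpha(t)-x_a(s),\qquad Y_{\alpha'}(t):=x_{\alpha'}(t)-x_b(s),\qquad Y_k(t):=(t-s)v_k,
$$
for a spectator $\alpha$ of $A$, a spectator $\alpha'$ of $B$ and a product $k$. There are no products if $c\notin\Gamma$. Let $\rho_1$ be the least distance, during $[s,T]$, between the centres of two members of $\Lambda(A)$ or of two members of $\Lambda(B)$. It stays away from zero by (H2), because $s-\tau(A)$ and $s-\tau(B)$ do. Let $\rho_2$ be the least value of $|Y_\alpha-Y_{\alpha'}|$, $|Y_\alpha-Y_k|$ and $|Y_{\alpha'}-Y_k|$ during $[s,T]$. We claim that $\rho_2$ stays away from zero.

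Let $\mathcal L$ be the collection of all $(x_\alpha(0),v_\alpha)$, each of the two clusters being taken in its own slice, and let $\mathcal V$ be the list of velocities of the products. The variable $(s,\mathcal L,\mathcal V)$ ranges over a compact set, and $\rho_1$, $\rho_2$ are continuous functions of it. So it is enough to show that $\rho_2>0$ almost everywhere for any weak limit of its laws. Such a limit is dominated by a limit $\mathfrak m$ obtained when $s$ ranges over $[0,T]$ independently of $A$ and $B$. The measure $\mathfrak m$ has two properties.

First, it is the product of $\d s$ and a measure in $(\mathcal L,\mathcal V)$. Indeed, let $G_0(s)$, $G_1(\mathcal L)$ and $G_2(\mathcal V)$ be continuous, with $\int_0^TG_0=0$. The integral of $G_2(\mathcal V)$ over $\omega$ is a fixed bounded measurable function $\overline G$ of $(w_a(s),w_b(s))$. By \eqref{Eq_erg} for the product flow,
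$$
\int_0^T\d s\,G_0(s)\,\overline G\big(\psi_{s/\eps}w,\psi_{s/\eps}w_*\big)\longrightarrow0
$$
in $L^1$ on sets of bounded energy. By (H1), it follows that $\int G_0G_1G_2\,\d\mathfrak m=0$.

Second, $v_a\ne v_b$ almost everywhere, and the velocities of the spectators have an absolutely continuous law given $(v_a,v_b,\mathcal V)$. Indeed, $\mathcal V$ is a fixed function of $(w_a(s),w_b(s),\omega)$, and \eqref{Eq_diff} is diffuse. So, up to an arbitrarily small mass, the joint law of these variables is bounded by the product of Lebesgue measure and a fixed measure in $(v_a,v_b,\mathcal V)$ which does not charge $\{v_a=v_b\}$. This bound passes to the limit.

Now, with vectors $d$ and $d'$ depending only on $\mathcal L$,
\begin{align*}
Y_\alpha(t)-Y_{\alpha'}(t)&=d+t(v_\alpha-v_{\alpha'})-s(v_a-v_b),\\
Y_\alpha(t)-Y_k(t)&=d'+t(v_\alpha-v_k)-s(v_a-v_k).
\end{align*}
By the second property, the coefficients of $t$ and $s$ are almost everywhere linearly independent, except in the second line when $v_k=v_a$. When they are independent, the expression can vanish for at most one value of $s$, which is a null event by the first property. When $v_k=v_a$, the second line equals $x_\alpha(t)-x_a(t)$, whose norm is at least $\rho_1>0$. The case of $Y_{\alpha'}-Y_k$ is symmetric, and the claim is proved.

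(iii) \emph{Regularity.} Suppose that $\rho_1$, $\rho_2$ and $1/L(c)$ are at least $\eta$, and let $\eps$ be small. There is no contact of $A$ and $B$ before $s-\delta$, and only $a$ and $b$ can be in contact during $[s-\delta,s]$. The free trajectories $a$ and $b$ have no contact before $s-\delta$ either, since $\eta\delta\gg\eps$. So $s$ is the first contact if and only if $c\in\Gamma$.

In this case, the atoms of $a\cup b$, moving by themselves, remain within $C\eps/\eta$ of the rays $Y_k$. So, during $[s,T]$, the spectators stay at distance at least $\eta/2$ from these atoms and from each other. These separate motions therefore form the motion of $A\cup B$. For $t\ge s+\delta$, the products are formed and are at least $\eta(t-s)/2\gg\eps^{3/4}$ apart. Since $\eta$ is arbitrary, we obtain (a), (b) and (H2).

(iv) \emph{Diffuseness.} Adjoin to \eqref{Eq_diff} an independent uniform variable $\sigma\in[0,1]$. Replace $s$ by $s':=s+\eps\sigma$, and move the spectators to time $s'$. This preserves the reference measure. Next, replace $(c,\sigma)$ by the states $\psi_\sigma w_k$ of the products at time $s'$. This is a fixed nonsingular map, by Lemma \ref{Lem_prod}. Finally, apply $\psi_{-s'/\eps}$ to all states and forget $s'$. The result is the variable in (H1), which is therefore diffuse.
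\end{proof}

\subsection{Convergence of the expansion}

We return to a general density $f_0$ satisfying Assumption \ref{Ass_f}. Since the flow preserves null sets, the formula
\begin{equation}\label{Eq_fn}
\int_\Z f_n^\eps(t)\,\varphi:=\frac{\eps^{-2(n-1)}}{n!}\int\mathbf 1_{\rm sep}\,(D_S\Xi_t)\,f_0^{\otimes n},\qquad S=\{1,\ldots,n\},
\end{equation}
defines a signed density $f_n^\eps(t)$ on $\Z$.

\begin{Proposition}[Convergence of the coefficients]\label{Prop_coef}
For all $n\ge1$ and $t\le T$, one has $f_n^\eps(t)\to f_n(t)$ in $L^1(\Z)$ and $a^\eps_n\to\int f_n(t)\varphi$.
\end{Proposition}

\begin{proof}
By Lemma \ref{Lem_count} and the Gaussian bound, the families in which some molecule has $h>R$ contribute to \eqref{Eq_an} and \eqref{Eq_fn} an amount which tends to zero as $R\to\infty$, uniformly in $\eps$ and $\varphi$. By \eqref{Eq_bil}, the coefficients \eqref{Eq_Wild} for the data $f_0\mathbf 1_{h\le R}$ converge to $f_n$. So we may assume that $f_0$ is carried by $\{h\le R\}$. The second claim then follows from the first, since linked families which are not separated are negligible.

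The density $f^\eps_n(t)$ is carried by $\{h\le nR\}$. Lemma \ref{Lem_count} and translation invariance give
\begin{equation}\label{Eq_unif}
\|f^\eps_n(t)\|_{L^1}+\int_\W\mathop{\rm ess\,sup}_x|f_n^\eps(t)|\le C.
\end{equation}
For small $\eps$, one has $f_1^\eps=f_1$ because $f_0$ is invariant. Let $n\ge2$, and assume the claim for smaller indices. All errors below are uniform in $\varphi$.

(i) \emph{Sum over collisions.} We discard the families having a subset which is either an irregular cluster, or a cluster of at least two molecules formed during $[t-\delta,t]$. They are negligible by Proposition \ref{Prop_reg} and Lemma \ref{Lem_count}. Suppose that two clusters $A$ and $B$ merge, as in (R1), into a regular cluster at a time $s\le t$. We then set
$$
\Delta(A,B):=\sum_{k\text{ product}}\varphi\big(k(t)\big)-\varphi\big(a(t)\big)-\varphi\big(b(t)\big),
$$
and otherwise $\Delta(A,B):=0$. Let $G_{A,s}(E)$ be equal to $1$ if $A$ and $E$ have no contact during $[0,s]$, and to $0$ otherwise. The merger of $A$ and $B$ takes place in the motion of $A\sqcup B\sqcup E$ exactly when $G_{A,s}(E)G_{B,s}(E)=1$. Following the lists from one merger to the next, we get for each $S'\subset S$
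$$
\Xi_t(S')=\sum_{\alpha\in S'}\varphi(\Phi^\eps_tz_\alpha)+\frac12\sum_{A\sqcup B\sqcup E=S'}\Delta(A,B)\,G_{A,s}(E)\,G_{B,s}(E).
$$
The operator $D_S$ annihilates the first sum. Since $G(E)=\sum_{U\subset E}D_UG$, it follows that
\begin{equation}\label{Eq_cover}
D_S\Xi_t=\frac12\sum_{A,B}\Delta(A,B)\sum_{U\cup U'=S\setminus(A\cup B)}(D_UG_{A,s})(D_{U'}G_{B,s}).
\end{equation}
A term vanishes unless $A\cup U$ and $B\cup U'$ are linked at time $s$. Indeed, if $A\cup U$ splits into two parts which do not meet, then $A$ lies in one of them, and $G_{A,s}(E)$ does not depend on the trace of $E$ on the other.

(ii) \emph{The terms with $U\cap U'\ne\varnothing$ are negligible.} The first time at which $A\cup U$ is linked depends on $A\cup U$ alone. So the event that $s$ follows it by less than $2\delta$ has touching measure $O(\delta)$ for the pair $(A\cup U,B)$, and can be discarded. The same applies to $B\cup U'$. In the remaining case, both families are linked at time $s-\delta$. As they intersect, so is $S$.

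Apply Lemma \ref{Lem_count}(a) repeatedly at time $s-\delta$, starting from the partition into $A$, $B$ and singletons, and stop when the block containing $A$ meets the block containing $B$. These two blocks are linked at time $T$. They meet by time $s-\delta$, and their subsets $A$ and $B$ touch at time $s$. This is negligible by Lemmas \ref{Lem_second} and \ref{Lem_count}(b).

(iii) \emph{The other terms factorise.} Up to a negligible set, we may replace the condition that $S$ be separated by the same condition on $A\cup U$ and on $B\cup U'$. We then integrate over the relative translation of these two families with \eqref{Eq_flux}. By Proposition \ref{Prop_reg}(b) and Lemma \ref{Lem_count}(b), we make an error $o(1)$ if, instead of the first contacts of $A$ and $B$, we count the collisions $c\in\Gamma$ between their observed molecules, at the times $s$ when both are clusters. For such a collision, with the first molecule centred at $x$, the quantity $\Delta(A,B)$ becomes
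$$
\Delta^\eps(s,x,c):=\sum_k\varphi\big(\Phi^\eps_{t-s}(x+\eps r_k,w_k)\big)-\varphi\big(\Phi^\eps_{t-s}(x,w)\big)-\varphi\big(\Phi^\eps_{t-s}(x+\eps r_*,w_*)\big).
$$
On the other hand, the partition into clusters gives, for each separated family $S_1$, the exact identity
$$
D_{S_1}\Xi_s=\sum_{A\sqcup U=S_1}\chi_s(A)\,\Xi_s(A)\,D_UG_{A,s}.
$$
So the observed molecules of $A$, weighted by $\chi_s(A)D_UG_{A,s}$, produce the density $f^\eps_l(s)$, with $l=|A\cup U|$. The same holds for $B$. There are $\binom nl$ choices of $A\cup U$, and the flux formula supplies a factor $\eps^2$. By Fubini's theorem,
\begin{equation}\label{Eq_Duh}
\int f_n^\eps(t)\,\varphi=\frac12\sum_{l=1}^{n-1}\int_0^t\d s\int\d x\int_\Gamma\d c\,F_l^\eps\,\Delta^\eps+o(1),
\end{equation}
where $F^\eps_l(s,x,c):=f^\eps_l(s,x,w)\,f^\eps_{n-l}(s,x+\eps r_*,w_*)$.

(iv) \emph{Passage to the limit.} By the induction hypothesis, the bound \eqref{Eq_unif} also holds for $f_l$ and $f_{n-l}$. With the continuity of translations in $L^1$, we obtain
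$$
F^\eps_l\longrightarrow f_l(s,x,w)f_{n-l}(s,x,w_*)\quad\hbox{in }L^1(\d s\,\d x\,\d c).
$$
In the terms of $\Delta^\eps$ which involve the products, write $\Phi^\eps_{t-s}=\Phi^\eps_{t-s-\eps\sigma}\Phi^\eps_{\eps\sigma}$ and average over $\sigma\in[0,1]$. The main term of \eqref{Eq_Duh} takes the form
$$
\int\d s'\int\d z\,J^\eps(s',z)\,\varphi\big(\Phi^\eps_{t-s'}z\big).
$$
Here the gain part of $J^\eps$ is the sum of the images of $\frac12F^\eps_l\,\d s\,\d x\,\d c\,\d\sigma$ under the maps
$$
(s,x,c,\sigma)\mapsto\big(s+\eps\sigma,\;x+\eps(r_k+\sigma v_k),\;\psi_\sigma w_k\big),
$$
and the loss part is defined in the same way from the two incoming molecules. For fixed $(c,\sigma)$, the shifts of $(s,x)$ tend to zero. By the continuity of translations and dominated convergence, $J^\eps$ converges in $L^1(\R\times\Z)$ to $\mathbf 1_{[0,t]}\sum_l\widetilde Q(f_l,f_{n-l})$. Finally, $\Phi^\eps_{t-s'}$ is the composition of the free transport with $\psi_{(t-s')/\eps}$. So \eqref{Eq_erg} replaces $\widetilde Q$ by $P\widetilde Q=Q$, and $f^\eps_n(t)$ converges in $L^1$ to the right-hand side of \eqref{Eq_Wild}.
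\end{proof}

We can now state the main result.

\begin{Theorem}[Boltzmann--Grad limit of a reacting gas]\label{Thm_main}
Let Assumptions \ref{Ass_V} and \ref{Ass_f} hold. There is $c_0>0$, depending only on the interaction, $N_0$ and $\beta$, with the following property. Let $T\in(0,\infty]$ satisfy $\varrho\min(T,1/2)\le c_0$, and let $f$ be the admissible solution of the reactive Boltzmann equation \eqref{Eq_Boltz}. Let the molecules be initially distributed according to \eqref{Eq_GC}, and let their atoms follow Newton's equations \eqref{Eq_Newton}. Then $f(t)$ is nonnegative and integrable, and
$$
\lim_{\eps\to0}\mathbb E\,\Big|\pi_t^\eps(\varphi)-\int_\Z f(t)\,\varphi\Big|=0
$$
for each finite $t\in[0,T]$ and each bounded Borel function $\varphi$ on $\Z$.
\end{Theorem}

\begin{proof}
We may assume that $|\varphi|\le1$. Proposition \ref{Prop_coef} and \eqref{Eq_series} give $\|f_n(t)\|_{L^1}\le C2^{-n}$. By dominated convergence, $\eps^2\,\mathbb E\,\Xi_t$ tends to $\sum_n\int f_n(t)\varphi=\int f(t)\varphi$. The convergence of $\pi_t^\eps(\varphi)$ follows from the variance bound in \eqref{Eq_series} and from \eqref{Eq_obs}. Taking $\varphi\ge0$ shows that $f(t)\ge0$.
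\end{proof}

\begin{Remark}
\begin{enumerate}
\item[(i)] If $\varrho\le2c_0$, the theorem holds for all times.
\item[(ii)] The function $\varphi$ need not be invariant under the internal motion. The randomness of the collision times is enough to make the limit invariant. No ergodicity is assumed, and the equation keeps track of every conserved quantity of a free molecule.
\item[(iii)] The equation contains the collisions with $\ell\ge3$ products, but not their inverses, although the dynamics of the atoms is reversible. Recombination requires three incoming molecules, and Proposition \ref{Prop_reg} shows that it does not contribute at this density.
\end{enumerate}
\end{Remark}

\begin{Example}[Many-body bonds, the end]
Theorem \ref{Thm_main} applies to each interaction of Example \ref{Ex_bond}. If $f_0$ is carried by single atoms, so is $f(t)$, since a collision of two atoms has two products. For a radial pair potential, \eqref{Eq_Boltz} is then the Boltzmann equation derived in \cite{PSS14}. If $f_0$ also charges bound states, the theorem gives the limiting concentration of each composition in each region of space.
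\end{Example}

\begin{Example}[Dissociation, the end]
In Example \ref{Ex_dis}, take $f_0=\varrho\,\e^{-\beta(h+|x|^2)}$ on the atoms $\mathsf C$ and on the pairs $\mathsf{AB}$ of negative internal energy, and $f_0=0$ elsewhere. Theorem \ref{Thm_main} applies. There is initially no free atom $\mathsf A$, but $Q(f_0,f_0)$ has a positive integral over these atoms. So the limiting equation produces them at a positive rate, determined by the three-body problem.
\end{Example}

\end{document}
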